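\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\muhom}{\mu hom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ind}{ind}
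\DeclareMathOperator{\cdeg}{c-deg}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}

\title{Vanishing of the contact degree \\ for families of cosphere bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every family of contactomorphisms of the cosphere bundle of a closed manifold of dimension at least $4$ has torsion contact degree. The same holds for twisted families, except possibly for one explicit class of fibers. For a single contactomorphism, we obtain that scalar elliptic Fourier integral operators have index zero in all dimensions at least $3$, which answers a question of Weinstein.
\end{abstract}

\section{Introduction}

This paper concerns the Fredholm index of quantized contact transformations. Let $X$ and $Y$ be closed connected manifolds of dimension $n\geq3$. A coorientation preserving contactomorphism $\phi\colon S^*X\to S^*Y$ determines a class of scalar elliptic Fourier integral operators $L^2(X)\to L^2(Y)$, all with the same index $\ind\phi$. Weinstein \cite{We75,We97} asked whether this class contains a unitary operator, and showed that it does exactly when $\ind\phi=0$. He also found $\ind\phi$ as a shift in the numbering of eigenvalues, when comparing Laplacians with symplectically conjugate geodesic flows.

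There is a topological formula for this index. Glue the two codisc bundles by $\phi$ to a closed manifold $Z$, and their symplectic tangent bundles by $d\phi$ to a complex vector bundle $\Theta$, stably isomorphic to $TZ$. Then
\begin{equation}\label{eq:index}
\ind\phi=\int_Z\Td(\Theta)=\int_Z e^{c_1(\Theta)/2}\hat A(\Theta).
\end{equation}
This is due to Epstein and Melrose \cite{EpMe} for $X=Y$ and to Leichtnam, Nest and Tsygan \cite{LNT} in general; see also \cite{Ep,BLTW}. In \cite{EpMe} the index is moreover extended to contactomorphisms of any closed contact manifold, under the name \emph{contact degree}.

Much less is known about the values of these invariants. Zelditch \cite{Ze} raised the possibility that the contact degree always vanishes. The first examples to the contrary were found very recently by Deeley, Goffeng, Masters and Rezaei \cite{DGMR}, using the $h$-principle for overtwisted contact structures. The same authors define the contact degree $\cdeg(\phi)\in K^0(B)$ of a fiberwise contactomorphism over a compact base $B$, and prove \cite[Theorem 3]{DGMR} that its Chern character is the fiber integral of the Todd class of the fiberwise mapping torus. They ask when the contact degree vanishes. For a single contactomorphism of $S^*X$, they note that it does for topological reasons if $n$ is odd or $n=4$, and they state the other dimensions as an open problem.

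We treat this problem for cosphere bundles, directly in families. The setting is the following. Let $E\to B$ and $E'\to B$ be smooth bundles over a closed connected manifold, with closed connected fibers $X$ and $Y$ of dimension $n$. Let $\phi$ be a smooth, coorientation preserving, fiberwise contactomorphism between their vertical cosphere bundles. Gluing as above gives a bundle $Z\to B$, which contains $E$ and $E'$, and a complex vector bundle $\Theta$ on $Z$. We call $X$ \emph{exceptional} if $\pi_1(X)$ is finite or virtually $\Z$ and the rational cohomology ring of its universal cover is generated by one element.

\begin{thm}\label{ThmMain}
Let $n\geq4$. Assume that $X$ is not exceptional, or that both bundles are trivial. Then
\[
\int_{Z/B}\Td(\Theta)=0\quad\text{in }H^*(B;\Q).
\]
In the first case, if $E$ and $E'$ are fiberwise oriented, there is moreover an $H^*(B;\R)$-subalgebra of $H^*(Z;\R)$ which contains the Pontryagin classes of $\Theta$ and restricts isomorphically onto both $H^*(E;\R)$ and $H^*(E';\R)$.
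\end{thm}

When $E=E'$, the contributions of the two codisc bundles to the Chern--Weil integral cancel. What remains is, up to sign, the Todd integral of the mapping torus. Together with \eqref{eq:index} and the known case $n=3$, this gives:

\begin{cor}\label{CorMain}
\begin{enumerate}[label=(\alph*)]
\item If $E=E'$ and the hypotheses of Theorem \ref{ThmMain} hold, then $\cdeg(\phi)$ is a torsion element of $K^0(B)$.
\item For all closed connected $X,Y$ of dimension $n\geq3$, every contactomorphism $\phi\colon S^*X\to S^*Y$ has $\ind\phi=0$. In particular, it is quantized by a unitary Fourier integral operator.
\end{enumerate}
\end{cor}

The proof has two parts. We first prove a signature theorem for constructible sheaves with smooth Legendrian microsupport. We then quantize $\phi$ by such a sheaf, whose slices have only scalar endomorphisms, and apply the signature theorem to it.

Several ideas are borrowed. Obtaining $L$-classes from self-dual sheaves goes back to \cite{CS,RW}, and the use of $K$-theory in microlocal sheaf theory to \cite{Be}. Related constraints on nearby Lagrangians are obtained with generating functions in \cite{AACK}. Our construction of sheaves follows Guillermou's doubling method \cite{Gu}, and the degree argument in it is the sheaf version of the fact that positively graded Chekanov--Eliashberg algebras have a unique augmentation. The local system $\cR$ below is modeled on the Rabinowitz complex \cite{GGV}. Lemma \ref{LemFree} is an analogue of the fundamental theorem of Hopf modules and of the extension of bundles with connection in \cite{BH}.

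\begin{remark}
We do not know whether the torsion class in Corollary \ref{CorMain}(a) can be non-zero. Non-trivial bundles with exceptional fiber, and families with $n=3$, are not covered either.
\end{remark}

\section{Preliminaries}

Section \ref{SubSheaves} collects the facts from microlocal sheaf theory that we use. In Section \ref{SubSign} we prove the signature theorem. In Section \ref{SubKernel} we attach to a contactomorphism a first kernel, which is in general of infinite rank.

\subsection{Sheaves modulo local systems}\label{SubSheaves}

Sheaves are unbounded complexes of real vector spaces, and all functors are derived. \emph{Stalks are graded homologically, and complexes of morphisms cohomologically.} We write $\MS(F)\subset S^*M$ for the microsupport at infinity, and $D'F=\sHom(F,\R_M)$. A \emph{local system} is a sheaf with $\MS=\emptyset$; it is \emph{finite} if its stalk has finite total dimension. A sheaf is \emph{simple along} a Legendrian submanifold $\Lambda$ if its microsupport is $\Lambda$ and its microstalks have dimension one. Its microlocalization is then a simple \emph{microsheaf} on $\Lambda$. By approximation and Gray's theorem, we take manifolds and contactomorphisms analytic, and Legendrians subanalytic.

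The following facts are standard.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F1} \cite[Chapters 4, 8]{KS} A sheaf $F$ simple along $\Lambda$ is weakly constructible, and its generization maps have finite dimensional cones. Hence $F$ is constructible as soon as one stalk is finite dimensional, and for compact $\Lambda$ almost all its homology sheaves are locally constant. For constructible $F$ there is Sato's triangle, where $\pi\colon\Lambda\to M$ is the projection:
\[
D'F\otimes F\to\sHom(F,F)\to\pi_*\R_\Lambda .
\]
\item\label{F2} \cite{GKS,Ku,KL} Contact isotopies act on sheaves, and a family microsupported on the trace of a Legendrian isotopy is determined by any one slice. Let $F,G$ have compact Legendrian microsupports. Then $\Hom(F,G)$ is unchanged by deformations during which these stay disjoint. For a positive flow $T_t$ and small $\epsilon>0$, we have $\Hom(F,G)=\Hom(T_{-\epsilon}F,G)$ and a triangle
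\[
\Hom(T_\epsilon F,G)\to\Hom(F,G)\to R\Gamma(S^*M;\muhom(F,G)).
\]
\item\label{F3} \cite{Gu,NS,KL} A microsheaf $\fF$ on a compact Legendrian has a \emph{double}. This is a family of compactly supported sheaves $D_s$, for small $s>0$, which tends to zero as $s\to0$, and such that $D_s$ has microsheaf $\fF\oplus T_s\fF[-1]$. There are maps $D_s\to D_{s'}$ for $s\leq s'$, inducing the identity of $\fF$.
\item\label{F4} \cite{Gu,Jin,NS} Simple microsheaves over $\Z$ on $\Lambda$ correspond to lifts of the stable Gauss map $\Lambda\to U/O$ to the $2$-connected cover. Simple real microsheaves differ from one another by shifts and rank one local systems.
\item\label{F5} \cite[Part 3]{Gu} Suppose that, near a point, $\MS(F)$ is a union of pieces lying in disjoint closed sets of directions. Then locally there is a map $\bigoplus F_i\to F$ with constant cone, where $\MS(F_i)$ is the $i$-th piece. If $\Lambda\to M$ has finite fibers, microsheaves on $\Lambda$ are, locally on $M$, the same as sheaves microsupported on $\Lambda$ modulo constant sheaves.
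\item\label{F6} \cite[Theorem 7.2.1]{KS} Let $Q(M)$ be the quotient of the category of sheaves by the local systems. A kernel which is simple along the twisted graph of a contactomorphism $S^*M\to S^*M'$ induces an equivalence $Q(M)\to Q(M')$, compatible with $\muhom$.
\end{enumerate}
The last fact is stated in \cite{KS} for bounded cohomologically constructible kernels. Its proof is microlocal, and by \ref{F1} a simple kernel is locally of this kind up to local systems.

The inclusion of local systems has a left adjoint $\lambda$ and a right adjoint $\rho$. For a geodesic or Reeb flow $T_t$ one has $\lambda F=\operatorname{colim}T_tF$ \cite{Ku}. We call $F$ \emph{reduced} if $\lambda F=0$. The sheaf $F^\circ=\fib(F\to\lambda F)$ is reduced, and $\Hom_Q(F,G)=\Hom(F^\circ,G)$.

Let now $M$ be simply connected of dimension $n$, and put $C_*(F)=R\Gamma_c(F)[n]$. Then $F$ is reduced if and only if $C_*(F\otimes V)=0$ for every local system $V$. Let $\Pi$ be the local system of chains on paths issuing from a point $x$. Its homology $U_M=H_*(\Omega M)$ is the enveloping algebra of $\fg_M=\pi_*(\Omega M)\otimes\R$, and it acts on the homology of every local system. Since $\lambda\R_x=\Pi[n]$, we get, for $x'\neq x$,
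\begin{equation}\label{eq:sky}
\Hom_Q(\R_x,\R_{x'})=C^*(\Omega M)[1-n],\qquad
\End_Q(\R_x)=\R\oplus C^*(\Omega M)[1-n].
\end{equation}
Comparing with Sato's triangle, the fiber of the microlocalization map $\End_Q(\R_x)\to C^*(S^{n-1})$ lies in degrees $\geq n$.

\subsection{A signature theorem for simple sheaves}\label{SubSign}

Let $N$ be closed and oriented, of dimension $d=4j$, and let $F$ be constructible and simple along a closed Legendrian $\Lambda\subset S^*N$. Evaluation and integration give a trace $R\Gamma(D'F\otimes F)\to\R[-d]$. The trace of a composition is a symmetric form on $H^{2j}(D'F\otimes F)$, whose signature we denote by $\sign F$.

By Sato's triangle, the unit of $\sHom(F,F)$ induces a map $C^*(N,\Lambda)\to R\Gamma(D'F\otimes F)$, where the pair refers to the mapping cylinder of $\pi$. Composing with the trace gives a class $c(F)\in H_d(N,\Lambda)$. Its boundary is a fundamental class of $\Lambda$, as one checks, after a generic isotopy, at a smooth point of the front. We orient $\Lambda$ accordingly.

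As $\Lambda$ is Legendrian, $(T\Lambda\oplus\R)\otimes\C\cong\pi^*TN\otimes\C$. So, if $P$ is a compact oriented manifold with $\partial P=\Lambda$, the bundles $TN\otimes\C$ and $TP\otimes\C$ glue to a bundle $\theta_P$ on $N\cup_\Lambda P$. Let $\ell=\prod(x_i/\tanh x_i)^{1/2}$, in terms of Chern roots. Thus $\ell(TN\otimes\C)$ is the Hirzebruch class $L(N)$.

\begin{prop}\label{PropSign}
If the microsheaf of $F$ is defined over $\Z$, then
\[
\sign F-\sign P=\langle\ell(\theta_P),\,c(F)-[P]\rangle .
\]
\end{prop}

We first prove a version without boundary. Let $V$ be an oriented manifold, and let $\cQ$ be the stack on $V$ of constructible sheaves modulo local systems. Let $\fF$ be a section of $\cQ$ and $\partial\fF$ its sheaf of endomorphisms. For any local lift $F$,
\[
\partial\fF=\cone\big(D'F\otimes F\to\sHom(F,F)\big),
\]
so that evaluation gives locally a map $t\colon\partial\fF\to\R_V[1]$.

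These local maps glue. Choose a triangulation adapted to $\fF$. On the open star of a simplex $\sigma$ there is a unique lift $F^\sigma$ with zero stalk on $\sigma$, and for $\sigma\leq\sigma'$ there are coherent maps $F^\sigma\to F^{\sigma'}$ with constant fiber. On the star of $\sigma'$ we then have
\[
\partial\fF[-1]\to D'F^{\sigma'}\otimes F^\sigma\to\R_V ,
\]
functorially in the pair $\sigma\leq\sigma'$. The pairs whose star contains a given point form a contractible poset. Extending by zero and taking the colimit therefore defines $t$ globally.

The symmetrization of $(a,b)\mapsto t(ab)$ makes $\partial\fF$ self-dual. Indeed, this is a local statement, and it follows from the Verdier duality between $D'F\otimes F$ and $\sHom(F,F)$. For closed $V$ of dimension $4j+1$, let $\sign\fF$ be the signature of the resulting form on $H^{2j}(V;\partial\fF)$; in other dimensions put $\sign\fF=0$. The unit and $t$ define a class $c(\fF)\in H_{\dim V-1}(V)$.

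\begin{lemma}\label{LemHirz}
For closed $V$, we have $\sign\fF=\langle L(V),c(\fF)\rangle$.
\end{lemma}
\begin{proof}
Both sides are bordism invariants of $(V,\fF)$. The space of functors from $\{0<\dots<m\}$ to perfect complexes, modulo constant ones, is the $m$-th term of Waldhausen's $S_\bullet$-construction \cite{Wa}. So $\fF$ amounts to a simplicial map from the barycentric subdivision of $V$ to $S_\bullet$. By simplicial approximation, the bordism group of pairs $(V,\fF)$ is $\Omega_*^{SO}(|S_\bullet|)$, where $|S_\bullet|=BK(\R)$.

This is a ring under external direct sum. The off-diagonal blocks of the endomorphisms of a direct sum contribute neither to the signature nor to $c$. Hence each side $s$ of the formula satisfies
\[
s(V_1\times V_2,\fF_1\boxplus\fF_2)=s(V_1,\fF_1)\sign V_2+s(V_2,\fF_2)\sign V_1,
\]
and it is enough to compare them on rational ring generators.

The rational homology of $BK(\R)$ is generated by its homotopy groups, and $K(\R)=\Z\times BGL(\R)^+$. As generators we may thus take the pairs $(V,0)$ and the pairs $(P\times S^1,\fF)$, where $\fF$ equals $W\boxtimes\R_{(0,\infty)}$ near $P\times\{0\}$ and zero elsewhere, for a flat vector bundle $W$ on a closed oriented $P$. For the latter, $\partial\fF$ is $\End W$ on $P\times\{0\}$ with its trace form, and $c(\fF)=\operatorname{rk}(W)[P]$, up to a common sign. Symmetric and skew endomorphisms, for a metric on $W$, split $\End W$ into a positive and a negative subbundle. Their difference is $\psi^2W$, whose Chern character is $\operatorname{rk}W$ because $W$ is flat. The twisted signature formula \cite{At,Me} gives $\sign(P;\End W)=\operatorname{rk}(W)\sign P$, as required.
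\end{proof}

\begin{proof}[Proof (Proposition \ref{PropSign})]
Let $\delta(F)$ be the difference of the two sides. By Hirzebruch's theorem and Novikov additivity, it does not depend on $P$. It is additive under disjoint unions, so it is defined even if only a multiple of $\Lambda$ bounds. It is invariant under contact isotopies, since each term is locally constant in such a family.

Let $\mathbf G$ be the $2$-connected cover of $U/O=\fib(BO\to BU)$. Consider codimension one maps $\pi\colon\Lambda\to N$ of closed manifolds, with $N$ oriented, together with a lift of the stable normal bundle to $\mathbf G$. Let $\Omega$ be their rational bordism group. By \ref{F4}, $F$ defines a class $[F]\in\Omega$.

We claim that $[F]=0$ implies $\delta(F)=0$. After taking disjoint copies, $\Lambda\to N$ bounds a map $C\to V$ with the same structure. Since $\dim C<\dim V$, the lift of $\Lambda$ to $S^*V$ extends over $C$, and the stable data give a formal Legendrian immersion. By Gromov's $h$-principle \cite{ElMi} and general position, we may assume that $C$ is an embedded Legendrian with finite projection, equal to the product of $\Lambda$ with a collar near the boundary. By \ref{F4} the microsheaf of $F$ extends over $C$, and by \ref{F5} it defines a section of $\cQ$ on $V$. Extend it to a section $\fF$ on the double of $V$, equal to $F\boxtimes\R_{(-\infty,0)}$ on the bicollar and to zero on the second half. Then
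\[
R\Gamma(\partial\fF)=\End(F)\times_{C^*(\Lambda)}C^*(C).
\]
Up to a common sign, $c(\fF)=c(F)-[C]$ and, by Novikov additivity, $\sign\fF=\sign F-\sign C$. As $\theta_C$ is stably pulled back from $TV\otimes\C$, Lemma \ref{LemHirz} proves the claim. So $\delta$ is a linear function on the span of the classes $[F]$.

By the Pontryagin--Thom construction, $\Omega$ is the rational oriented bordism of the infinite loop space of the suspended Thom spectrum of $\mathbf G$. The ring $H^*(\mathbf G;\Q)$ is exterior on the higher Maslov classes $\mu_5,\mu_9,\dots$. Hence $\Omega$ is detected by the numbers
\[
\int_Np_I(N)\,\pi_!(\mu_{J_1})\cdots\pi_!(\mu_{J_r}),\qquad r\geq0,
\]
where the $\mu_{J}$ are monomials, and it is graded by $r$. Let $F_q$ be the direct sum of $q$ small, pairwise disjoint Reeb push-offs of $F$. Then $[F_q]=\sum_rq^r[F]_r$, while $\delta(F_q)=q\,\delta(F)$. It follows that $\delta(F)=\delta([F]_1)$.

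Finally, compare $F$ with $D'F$, whose microsupport is antipodal to $\Lambda$. The endomorphism algebras are opposite, with the same trace, and $\theta_P$ is replaced by its conjugate. So $\delta(D'F)=\delta(F)$. On the other hand, each $\mu_{4i+1}$ changes sign. Since $\dim\Lambda\equiv3\bmod4$, a number with $r=1$ contains an odd number of these classes. Thus $[D'F]_1=-[F]_1$, and $\delta(F)=0$.
\end{proof}

\subsection{The kernel of a contactomorphism}\label{SubKernel}

In this subsection $n\geq4$, and $X,Y$ denote the \emph{universal covers} of two closed manifolds with contactomorphic cosphere bundles. The contactomorphism identifies their fundamental groups with one group $\Gamma$, and lifts to a $\Gamma$-equivariant $\phi\colon S^*X\to S^*Y$. We let $Z$ be the union of the codisc bundles of $X$ and $Y$, and put $\Sigma_x=\phi(S_x^*X)$.

\begin{lemma}\label{LemFiber}
Up to shift and isomorphism, there is exactly one reduced sheaf on $Y$ simple along $\Sigma_x$. Its only endomorphisms of degree $\leq0$ are the scalars.
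\end{lemma}
\begin{proof}
Let $T_t$ be the geodesic flow of an invariant metric on $X$, transported to $S^*Y$. Write $\Sigma=\Sigma_x$. Being $2$-connected, $\Sigma$ carries a simple microsheaf $\fF$, unique up to shift. The times $t>0$ at which $T_t\Sigma$ meets $\Sigma$ form a discrete set, and we call them \emph{critical}. We claim that
\begin{equation}\label{eq:chords}
c_t=R\Gamma\muhom(T_t\fF,\fF)\quad\text{lies in degrees}\geq n-1\quad\text{for }t>0.
\end{equation}
Move the second argument to $\Sigma_{x'}$, with $x'$ close to $x$ and not conjugate to it. By \ref{F2}, $c_t$ becomes an iterated extension of lines, one for each transverse crossing. The degree of each line is a Maslov index \cite[Section 7.5]{KS}. As $S^*X$ is simply connected, it can be computed on $X$, from the sheaves $T_t\R_x$ and $\R_{x'}$. There $T_t$ is a composition of kernels $\R_{\{\mathrm{dist}<\epsilon\}}[n]$. So the stalk of $T_t\R_x$ at $x'$ is the chain complex of a space of broken geodesics, shifted by $n$. By \ref{F2}, our lines are summands of a relative cochain complex shifted by $1-n$. This proves \eqref{eq:chords}.

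Suppose that $G,G'$ are reduced, with microsheaf $\fF$. Then $G=\operatorname{colim}\fib(G\to T_tG)$. So $\Hom(G,G')$ is the limit of a tower which starts with $C^*(\Sigma)$ and has fibers $c_t$. Uniqueness and the last assertion follow.

For existence, we first construct a family $\cG=(\cG_t)_{t>0}$ of compactly supported sheaves. It is required to be simple along the union of the constant family $\Sigma$ and the trace $\widehat\Sigma$ of $T_t\Sigma$, with $\cG_t$ having microsheaf $\fF\oplus T_t\fF[-1]$ at non-critical times. For small $t$ we take the double $D_t$.

Suppose $\cG$ is defined on $(0,t_0)$. Choose non-critical $a<t_0<b$, with no critical time in $[a,t_0)$ and with $s=b-a$ small but bounded below independently of $t_0$. By \ref{F2}, the fiber of the microlocalization map
\[
\Hom(T_aD_s[-1],\cG_a)\to C^*(T_a\Sigma)
\]
is $\Hom(T_{a+\epsilon}D_s[-1],\cG_a)$. Shrinking $s$ to zero shows that this fiber is an iterated extension of the $c_t[1]$ with $a<t<b$. It lies in degrees $\geq n-2\geq2$, so $1\in H^0(T_a\Sigma)$ lifts to a morphism $u$. The cones of
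\[
T_aD_{t-a}[-1]\to T_aD_s[-1]\xrightarrow{u}\cG_a,\qquad a<t<b,
\]
form a family of the required kind, which tends to $\cG_a$ as $t\to a$. By \ref{F2} it agrees with $\cG$ on $(a,t_0)$. So $\cG$ extends to $(0,b)$, and inductively to $(0,\infty)$.

It remains to remove the constant component. Let $\vartheta$ be the covariable of $t$. On $\widehat\Sigma$ it has a fixed sign and satisfies $|\vartheta|\geq c|\xi|$, for a constant $c>0$; let $\mathcal C$ be this closed cone. There are natural maps from $\cG$ to its translates $\cG_{\bullet+\eta}$, $\eta\geq0$. By \ref{F5}, $\cG$ is locally, up to constants, the sum of a sheaf independent of $t$ and of a sheaf microsupported in $\mathcal C$. Hence $\cone(\cG\to\cG_{\bullet+\eta})$ is microsupported in $\mathcal C$. This holds first locally for small $\eta$, then for all $\eta$ by composition, and then for the colimit over $\eta$. The colimit is the cone of a map from $\cG$ to a constant family. It therefore agrees microlocally with $\cG[1]$ where $\vartheta\neq0$, and so it is simple along $\widehat\Sigma$. Take a slice, apply $T_{-t}$, and pass to the reduced part.
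\end{proof}

For a sheaf $K$ on $X\times Y$, we denote by $K_x$ and $K^y$ its slices on $Y$ and on $X$.

\begin{lemma}\label{LemKernel}
There is a sheaf $K$ on $X\times Y$, simple along the twisted graph of $\phi$, all of whose slices are reduced.
\end{lemma}
\begin{proof}
By Lemma \ref{LemFiber} and \ref{F2}, kernels with reduced slices $K_x$ exist locally on $X$, uniquely up to shifts and scalars. They glue to a kernel twisted by a $\Gamma$-invariant class $w\in H^2(X;\R^\times)=\Hom(\pi_2X,\R^\times)$.

Suppose that $w$ is non-trivial on some $2$-sphere. Twisted local systems then vanish on every connected open set containing a translate of this sphere. By \ref{F6}, $\R_y$ corresponds to a simple twisted sheaf $F_y$ on $X$, and $\Hom(F_y,F_{y'})=C^*(\Omega Y)[1-n]$ for $y\neq y'$. By \ref{F1}, $F_y$ is bounded. This is impossible if $Y$ is compact, because $H^*(\Omega Y)$ is then unbounded. If $Y$ is not compact, $F_y$ vanishes on the unbounded components of the complement of its front. So it has compact support, and $\Hom(F_y,F_{gy})=0$ for some $g\neq1$ in $\Gamma$, again a contradiction. Thus $w$ is trivial.

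Let $\Phi$ be the functor with kernel $K$. If $V$ is a local system on $X$, then $\Phi(V)$ is a local system, and it is reduced because the $K_x$ are. So it vanishes, which says that the $K^y$ are reduced.
\end{proof}

By \ref{F6}, $\Phi\colon Q(X)\to Q(Y)$ is an equivalence, and $\Hom(K_x,K_{x'})$ is given by \eqref{eq:sky}. Notice that the situation is symmetric in $X$ and $Y$.

Put $K'=(D'K)^\circ$. The slices of $K$ and $K'$ are reduced parts of bounded sheaves, so their stalks are bounded below. The natural map $K\to D'K'$ is microlocally an isomorphism. We thus get a triangle
\begin{equation}\label{eq:R}
\cR[-1]\to K\to D'K'\to\cR
\end{equation}
in which $\cR$ is a local system on $X\times Y$. The slices of $D'K'$ are right orthogonal to local systems. Hence $\cR[-1]$ restricts to $\rho K_x$ and to $\rho K^y$ on slices.

\begin{lemma}\label{LemTwist}
Let $W$ be a finite local system on $Z$ with homology in degrees $[0,n-2]$, and let $W_X,W_Y$ be its restrictions. Then $K\otimes W_X\cong K\otimes W_Y$.
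\end{lemma}
\begin{proof}
The two sheaves have the same microsheaf. The fiber of the microlocalization map on $\Hom(K\otimes W_X,K\otimes W_Y)$ is the cohomology of a local system on $X$. Its stalk is filtered by shifts of $\fib(\End K_x\to C^*(\Sigma_x))$, which lies in degrees $\geq n$. The shifts are by at most $n-2$, so the stalk lies in degrees $\geq2$. Therefore the identity lifts to a morphism. Its cone is a reduced local system, hence zero.
\end{proof}

\begin{definition}
We say that $K$ is \emph{normal} if $H_i(\cR)=0$ for $2\leq i\leq n-1$, if $\dim H_n(\cR)=1$, and if the slices $G_x$ of
\[
G=\cone\big((\tau_{\geq n}\cR)[-1]\to K\big)
\]
are constructible with compact support.
\end{definition}

For instance, if $\phi$ is the identity and $K_x=\R_x^\circ$, then $H_*(\cR)=U_X[n]\oplus U_X^\vee[1]$, and $G$ is the constant sheaf on the diagonal.

\begin{lemma}\label{LemNormal}
If $K$ is normal, then $\End(G_x)=\R$, and $\Hom(G_x,G_{x'})=0$ for $x\neq x'$.
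\end{lemma}
\begin{proof}
We have $\lambda G_x=\tau_{\geq n}\cR_x$ and $\rho G_{x'}=(\tau_{\leq1}\cR_{x'})[-1]$. So the first term of the triangle
\[
\Hom(\lambda G_x,G_{x'})\to\Hom(G_x,G_{x'})\to\Hom(K_x,K_{x'})
\]
lies in degrees $\geq n$. By \eqref{eq:sky}, the middle term lies in degrees $\geq n-1$, apart from the scalars when $x=x'$. For $x\neq x'$ the microsupports are disjoint, so $\Hom(G_x,G_{x'})=\Hom(G_{x'},G_x)^\vee[-n]$, and both vanish. For $x=x'$, Sato's triangle reads
\[
\End(G_x)^\vee[-n]\to\End(G_x)\to C^*(S^{n-1}).
\]
In degrees $\geq2$ the first term has only the class dual to the identity. By self-duality of the triangle, this class is the boundary of the top class of the sphere. The claim follows.
\end{proof}

\section{Vanishing of the contact degree}

We now prove Theorem \ref{ThmMain}. Most of the work consists in showing that a shift of $K$ is normal. The argument depends on the number of ends of $\Gamma$, and is organized as follows.
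\begin{enumerate}[align=left,leftmargin=*,label=Step \arabic*.]
\item We prove normality when $\Gamma$ has one end or infinitely many.
\item For virtually cyclic $\Gamma$, outside the exceptional case, we find a local system to which Lemma \ref{LemTwist} applies. We deduce normality when $\Gamma$ has two ends.
\item We prove normality when $\Gamma$ is finite.
\item We glue the sheaves $G$ to a constructible kernel on $E\times_BE'$.
\item We apply Proposition \ref{PropSign} to this kernel.
\item We treat trivial bundles with exceptional fiber.
\end{enumerate}
In Steps 1--3 we keep the notation of Section \ref{SubKernel}, so that $X$, $Y$ and $Z$ are simply connected.

\paragraph{Step 1.}
Let $\Gamma$ be infinite. Denote by $\mathsf T_x\subset Y$ and $\mathsf T^y\subset X$ the compact fronts of $K_x$ and $K^y$. Given an end $e$ of $X$, take $x$ in the component of $X\setminus\mathsf T^y$ containing $e$. The stalks of $K$ and $K'$ at $(x,y)$ then depend only on $e$, up to isomorphism. Let $h(e)$ and $h'(e)$ be their lowest non-zero degrees.

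\begin{lemma}\label{LemRays}
If $e\neq e'$, or if $e=e'$ is the only end, then $h(e)+h'(e')=n-2$, and both lowest homology groups have dimension one.
\end{lemma}
\begin{proof}
For a proper ray $r$ in $X$, let $N(r)=\bigcup_t\mathsf T_{r(t)}$. This set is within bounded distance of the image of $r$ under an equivariant quasi-isometry $X\to Y$. We can thus choose rays $r,r'$ towards $e,e'$ with $N(r)\cap N(r')=\emptyset$. With one end, take two distant tails of a geodesic line. Let $x,x'$ be their origins.

Restrict $K$ to $r\times Y$, and let $P_!$ and $P_*$ be its two direct images on $Y$. Put
\[
M=\cone(P_!\to P_*),\qquad A=\fib(P_*\to K_x).
\]
Then $M$ is a local system, whose stalk is that of $K$ at the end $e$. The sheaf $P_!$ is reduced, as the $K_{r(t)}$ are. Both $A$ and $P_!$ are supported in $N(r)$, so $K_x\cong M$ outside $N(r)$. In the same way, $K'$ and $r'$ give a local system $M'$ with $K'_{x'}\cong M'$ near $N(r)$.

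Now $P_!\otimes K'_{x'}=P_!\otimes M'$ and $M\otimes K'_{x'}$ have zero homology, hence so does $P_*\otimes K'_{x'}$. Using also that $K_x$ and $P_!$ are reduced, we get
\[
C_*(K_x\otimes K'_{x'})[-1]=C_*(A\otimes M')=C_*(P_*\otimes M')=C_*(M\otimes M').
\]
The dual of $C_*(K_x\otimes K'_{x'})$ is $\Hom(K_x,D'K'_{x'})=C^*(\Omega X)[1-n]$. So the lowest homology of $C_*(M\otimes M')$ is a line in degree $n-2$. As $Y$ is simply connected, this is the tensor product of the lowest homologies of $M$ and $M'$.
\end{proof}

If there is one end, or there are at least three, the lemma shows that $h$ and $h'$ are constant. With two ends, the same is true as soon as $h$ is constant. In all these cases, shift $K$ so that $h=n-1$ and $h'=-1$. Let $x$ lie in an unbounded component of $X\setminus\mathsf T^y$. At $(x,y)$, the stalk of $K[1]$ lies in degrees $\geq n$, and that of $D'K'$ in degrees $\leq1$. By \eqref{eq:R}, $\cR$ has the required homology, and $G$ vanishes at $(x,y)$. By cocompactness, this applies to every $y$ far enough from $\mathsf T_x$. So $G_x$ has compact support, and it is constructible by \ref{F1}. Thus $K$ is normal.

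\paragraph{Step 2.}
The next lemma is purely topological.

\begin{lemma}\label{LemProbe}
Suppose that $\Gamma$ is finite or virtually $\Z$, and that $H^*(X)$ is not generated by one element. Then there are a local system $W$ as in Lemma \ref{LemTwist} and a class $\alpha\in\pi_j(X)$, with $j\leq n-1$ odd, which acts non-trivially on the homology of the stalk of $W$.
\end{lemma}
\begin{proof}
The pair $(Z,X)$ is $(n-1)$-connected, and $H^i(Z,X)=H^{i-n}(Y)$. Passing to a subgroup, we assume that $\Gamma$ is trivial or $\Z$, and preserves orientations.

Suppose first that $H^*(X)$ is finite dimensional. It satisfies Poincaré duality in dimension $d=n$ if $\Gamma$ is trivial, and $d=n-1$ otherwise \cite{Mi}. If $\pi_j(Z)\otimes\R\neq0$ for some odd $j\leq n-1$, we take $W=\tau_{\leq j-1}\Pi$.

If not, the minimal model shows that a polynomial ring on even generators maps to $H^*(Z)$ bijectively in degrees $<n$, and injectively in degree $n$. Let $a\neq0$ be a class of lowest positive degree $k$ in $H^*(X)$. By hypothesis $k<d$, so $2k\leq d$, and $k$ and $d$ are even. Multiplication by $a$ is injective into degrees $\leq d-2$. By duality, it is onto in all degrees $>k$. Hence $H^*(X)$ is generated by $H^k(X)$, whose dimension $b$ must be at least $2$. The space $H^{2k}(Z)$ has dimension at most $b$ if $2k<n$, and at most $2$ if $2k=n$. But it contains $\mathrm{Sym}^2H^k(X)$, a contradiction.

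Suppose now that $H_k(X)$ is infinite dimensional, with $k$ minimal. Then $\Gamma=\Z$, and duality over $\R[t^{\pm1}]$ gives $2k\leq n$. By the Hurewicz theorem modulo groups of finite rank, some $\beta\in\pi_k(X)$ is non-torsion in the $\R[t^{\pm1}]$-module $H_k(X)=H_k(Z)$. So there is a compactly supported closed $k$-form $a$ on $Z$ with $a(\beta)=1$. If $k$ is odd, take $\alpha=\beta$ and the rank two local system defined by $a$. If $k$ is even, let $a',\beta'$ be distant translates of $a,\beta$. As $a\wedge a'=0$, the superconnection $d+aE_{12}+a'E_{23}$, built from elementary matrices, is flat. It defines a rank three local system in degrees $[0,2k-2]$, on which the Whitehead product $\alpha=[\beta,\beta']$ acts by $\pm E_{13}$.
\end{proof}

Let now $\Gamma$ have two ends $e_\pm$, under the hypotheses of Lemma \ref{LemProbe}. By Step 1, we only have to exclude that $h(e_+)>h(e_-)$. Suppose this holds, and write $h=h(e_+)$. Lemma \ref{LemRays} gives $-h'(e_+)\leq h-n+1$. By \eqref{eq:R}, $H_i(\cR)=0$ for $h-n+2\leq i\leq h$. Hence the truncation $\tau_{>h}$ of $\cR$ commutes with tensoring by $W_X$ or $W_Y$. So does $\rho$, since $W$ is finite. By Lemma \ref{LemTwist}, the sheaf $\widetilde G=\cone((\tau_{>h}\cR)[-1]\to K)$ satisfies $\widetilde G\otimes W_X\cong\widetilde G\otimes W_Y$.

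The slice $\widetilde G^y$ vanishes near $e_+$, so it is constructible. On the component of $X\setminus\mathsf T^y$ containing $e_-$, it is a finite local system $V$, non-zero in degree $h(e_-)$. Choose $y$ so that this component contains a sphere representing $\alpha$. On this sphere $V\otimes W_X\cong V\otimes W_y$, where $W_y$ is the stalk.

The class $\alpha$ acts as an even primitive element. Let $p\geq0$ and $q\geq1$ be maximal such that $\alpha^p\neq0$ on $V$ and $\alpha^q\neq0$ on $W_X$. Then $\alpha^{p+q}$ acts on $V\otimes W_X$ as $\binom{p+q}{p}\alpha^p\otimes\alpha^q\neq0$, and on $V\otimes W_y$ as zero. This contradiction shows that a shift of $K$ is normal.

\paragraph{Step 3.}
Let $\Gamma$ be finite, so that $X$ and $Y$ are compact. Their cohomology rings agree in degrees $\leq n-2$. By Poincaré duality, one is generated by one element if and only if the other is.

Let $H$ be the homology of a stalk of $\cR$. It carries commuting actions of $U_X$ and $U_Y$. By \ref{F1}, the homology sheaves of $K_x$ are constant modulo finite dimensional spaces. The lowest infinite dimensional one would survive in $C_*(K_x)=0$, so there is none. The same holds for $K'$. By \eqref{eq:R}, $H$ is finite dimensional in each degree, and $\cR[-1]\to K$ is an isomorphism in high degrees.

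\begin{lemma}\label{LemHopf}
If $H^*(X)$ is not generated by one element, then $K_x\otimes V$ is a direct sum of shifts of $K_x$, for every finite local system $V$ on $Y$.
\end{lemma}

\begin{lemma}\label{LemFree}
There are a graded vector space $P$, bounded below and of finite type, and a $U_Y$-linear map $U_Y\otimes P\to H$ which is bijective in high degrees.
\end{lemma}

\begin{proof}[Proof (Lemma \ref{LemHopf})]
Let $F$ be a sheaf on $X$ with $\MS(F)\subset S^*_xX$. Let $\omega(F)$ be its microstalk at a fixed covector, and $\psi(F)$ its stalk at a point close to $x$. There are natural triangles
\[
\psi(F)[-1]\xrightarrow{\mathrm{can}}\omega(F)\to F_x,\qquad
R\Gamma_{\{x\}}F\to\omega(F)\xrightarrow{\mathrm{var}}\psi(F)[1-n].
\]
The algebra $U_0=H_*(\Omega(X\setminus x))$ acts on $H_*\psi(F)$. For $g\in U_0$, put $u_g=\mathrm{can}\circ g\circ\mathrm{var}$. This is an endomorphism of $H_*\omega(F)$, depending only on the class of $F$ in $Q(X)$.

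Take for $F$ the reduced sheaf with $\Phi(F)=K_x\otimes V$ in $Q(Y)$. We claim that all $u_g$ vanish. Otherwise, as $\omega(F)$ is finite dimensional, there is a largest degree $m$ containing some $g_0$ with $u_{g_0}\neq0$. Let $W,\alpha$ be as in Lemma \ref{LemProbe}. Applying Lemma \ref{LemTwist} twice,
\[
\Phi(F\otimes W_X)\cong K_x\otimes W_Y\otimes V\cong K_x\otimes W_x\otimes V .
\]
So $F\otimes W_X$ is a sum of shifts of $F$, and $u_g$ vanishes on it for $|g|>m$.

On the other hand, $u_g$ acts on $\omega(F\otimes W_X)=\omega(F)\otimes W_x$ by $\sum\pm u_{g'}\otimes g''$, where $\sum g'\otimes g''$ is the coproduct of $g$. The class $\alpha$ lifts to $X\setminus x$. Choose a matrix coefficient $f\in H^{j-1}(\Omega(X\setminus x))$ of $W$ with $f(\alpha)\neq0$. As $\alpha$ is even and primitive, $f$ is not nilpotent. The cohomology of the loop space is free graded commutative, so multiplication by $f$ is injective. Its transpose $g\mapsto\sum g'f(g'')$ is therefore onto. A preimage $g$ of $g_0$ has degree $m+j-1>m$, and $u_g\neq0$ on $F\otimes W_X$. This proves the claim.

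Next, the image of $\mathrm{var}$ generates $H_*\psi(F)$ over $U_0$. Consider first $\R_x^\circ$, for which $\psi=\Pi[n-1]$. The second triangle shows that $\mathrm{var}$ hits the unit. Moreover $U_0\to U_X$ is onto. This is the theorem of Halperin and Lemaire \cite{HL}, valid for closed simply connected manifolds whose cohomology is not generated by one element. Our $F$ is an iterated extension of $\dim H_*(V_y)$ shifts of $\R_x^\circ$, and $\omega(F)$ has that same dimension. So the long exact sequences of $\omega$ split, and the assertion follows by induction on the number of extensions.

It follows that $\mathrm{can}=0$, so $H_*\omega(F)$ injects into $H_*(F_x)$. A retraction gives a map $F\to\R_x\otimes H_*\omega(F)$ which is an isomorphism on microstalks, hence in $Q(X)$.
\end{proof}

\begin{proof}[Proof (Lemma \ref{LemFree})]
We begin with a construction. Let $V$ be a finite local system on $Y$, with a map $\R_Y\to V$ sending $1$ to a non-zero class $1\in H_0(V_y)$. Suppose that $K_x\otimes V$ is a sum of shifts of $K_x$. The map $K_x\to K_x\otimes V$ is non-zero on microstalks, so it has a retraction $r$. Applying $\rho$ gives a $U_Y$-linear map $H\otimes H_*(V_y)\to H$. Each $f\in H_*(V_y)$ thus defines an operator $\hat f$ on $H$, with
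\[
\hat1=\mathrm{id},\qquad[\eta,\hat f]=\widehat{\eta f}\quad\text{for }\eta\in\fg_Y .
\]
As $x$ varies, $\Hom(K_x\otimes V,K_x)$ is a local system on $X$, bounded below in cohomological degree. So each even $\zeta\in\fg_X$ acts nilpotently on $r$, and $(\operatorname{ad}\zeta)^i\hat f=0$ for large $i$.

\emph{First case: $H^*(Y)=\R[a]/(a^{m+1})$.} Here $U_Y=\R[z]$ if $m=1$. If $m\geq2$, then $U_Y=\R[z]\otimes\R[\eta]/(\eta^2)$, with $\eta$ odd and dual to $a$. A bounded truncation $F$ of $K_x$ is constructible, so $\lambda F$ is a finite extension of shifts of $\Pi$. Its homology is finitely generated and agrees with $H$ in high degrees. Hence $z$ is bijective in high degrees, which settles $m=1$.

For $m\geq2$ we have $|a|\leq n-2$, so $a$ acts as zero on $K_x$ by \eqref{eq:sky}. The construction above, applied to the rank two local system defined by $a$, gives an operator with $[\eta,\hat f]=1$. So $\eta$ is acyclic on $H$. Therefore $H[z^{-1}]$ is free of finite rank over $U_Y[z^{-1}]$, and we take for $P$ the span of a basis lying in high degrees.

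\emph{Second case: $H^*(Y)$ is not generated by one element.} By Lemma \ref{LemHopf}, the construction applies to all $V=(\tau_{\leq N}\Pi)^\vee$, and also with $X$ and $Y$ exchanged. By \cite{VS}, the even parts of $\fg_X$ and $\fg_Y$ have dimension at least two.

Fix an even $\zeta\neq0$ in $\fg_X$. The construction on $X$ gives an operator $\partial$ with $[\zeta,\partial]=1$. Then $\R[\partial]\otimes\ker\zeta$ injects into $H$. As $H$ has finite type, $\ker\zeta$ is bounded above, and so is the $\zeta$-power torsion of $H$. This torsion is stable under $U_Y$ and under all the $\hat f$. Let $\overline H$ be the quotient.

We claim that $\overline H$ is bounded below. Since $\zeta$ is injective on it, it suffices to show that $H^\infty=\bigcap_i\zeta^i\overline H$ vanishes. This is a graded $\R[\zeta^{\pm1}]$-module of finite rank, stable under $U_Y$ and the $\hat f$. Its $\zeta$-linear endomorphisms have uniformly bounded dimension in each degree.

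Choose independent homogeneous even elements $\eta_1,\eta_2\in\fg_Y$. They are independent in the abelianization of the Lie algebra that they generate, and $U_Y$ is free over the enveloping algebra of the latter. So there are $f_1,f_2\in U_Y^\vee$ with $\eta_if_j=\delta_{ij}1$. Commutators with $\hat f_1,\hat f_2$ act on the monomials $\eta_1^p\eta_2^q$ as partial derivatives. If $H^\infty\neq0$, these monomials therefore act on it by linearly independent operators. The number of them in a given degree is unbounded, which proves the claim.

Finally, $\overline H$ is free over $U_Y$. Indeed, the construction gives by adjunction a $U_Y$-linear section of the counit $\overline H\otimes(U_Y/U_Y^{>N})\to\overline H$. The source agrees with the free module $\overline H\otimes U_Y$ in a range of degrees growing with $N$. Hence $\mathrm{Tor}_1^{U_Y}(\R,\overline H)=0$. Lifting a basis of $\overline H$ to $H$ concludes the proof.
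\end{proof}

Lemma \ref{LemFree} gives a map $\Pi\otimes P\to\cR_x$. The sheaf $F=\cone(\Pi\otimes P[-1]\to K_x)$ is constructible, and $\lambda F=\Pi\otimes P$. So $P=C_*(F)$ is finite dimensional. The stalk of $\rho F$ is
\[
\Hom(\Pi,F)=C_*(F\otimes\Pi^\vee)[-n]=C_*(\lambda F\otimes\Pi^\vee)[-n]=U_Y^\vee\otimes P[-n].
\]
We obtain a triangle
\[
\End(P)\otimes U_Y^\vee[-n]\to\End(F)\to\R\oplus U_X^\vee[1-n]
\]
whose middle term is finite dimensional. As $U_X$ is infinite dimensional, $P\neq0$. Moreover $\dim(U_X)_i\geq\dim P\cdot\dim(U_Y)_i$ for large $i$. By symmetry, $\dim(U_Y)_i\geq\dim(U_X)_i$ for large $i$. Hence $\dim P=1$.

Since $\cR_x=\cone(\rho F\to\lambda F)$, after a shift we have $H=U_Y[n]\oplus U_Y^\vee[1]$. The slices of $G$ are bounded and of finite type, so $K$ is normal.

\paragraph{Step 4.}
We return to the notation of the introduction. Replacing $B$, $E$ and $E'$ by corresponding finite covers does not affect the vanishing of the Todd integral. So we assume that $B$ is oriented and the bundles are fiberwise oriented. We consider three situations:
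\begin{enumerate}[label=(\roman*)]
\item $X$ is not exceptional;
\item $B$ is a point and $\pi_1(X)$ is finite;
\item $B$ is simply connected, $E=E'=B\times X$, and $\phi$ is the identity on one fiber.
\end{enumerate}

\begin{lemma}\label{LemGlobal}
In each of these situations there is a constructible sheaf $\mathcal K$ on $E\times_BE'$, simple along the Legendrian traced by the twisted graphs of $\phi$, such that $\End(\mathcal K_x)=\End(\mathcal K^y)=\R$ for all $x\in E$ and $y\in E'$.
\end{lemma}
\begin{proof}
For $x\in E$, consider the universal cover of the corresponding fiber of $E'$, with a chosen lift of the sphere $\Sigma_x$. These covers form a bundle over $E$, on which the reduced kernel exists locally over $E$, uniquely up to shifts and scalars. The monodromy of the shift is a homomorphism $\mu\colon\pi_1(E)\to\Z$.

We check that $\mu=0$. In case (i) with $\Gamma$ infinite, the number $h$ of Step 1 fixes the shift. In case (i) with $\Gamma$ finite, $\mu\neq0$ would make $H$ periodic, whereas the dimensions of $U_Y$ are unbounded. In case (ii), $\pi_1(E)$ is finite. In case (iii), $\mu$ is determined on the fiber where $\phi$ is the identity.

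By Steps 1--3, or by the example of the identity, some shift is normal over one point of $B$. By \ref{F2} it stays normal over all of $B$. A trivialization of the line $H_n(\cR)$ removes the scalar automorphisms. Hence the local kernels glue, and so do the sheaves $G$. Let $\mathcal K$ be the direct image of $G$ under the covering map to $E\times_BE'$, which is proper on the support. By Lemma \ref{LemNormal},
\[
\End(\mathcal K_x)=\bigoplus_{g\in\Gamma}\Hom(G_x,G_{gx})=\R .
\]
The same argument applies to the transposed kernel.
\end{proof}

\paragraph{Step 5.}
We work with real coefficients, in one of the situations (i)--(iii). Let $\Lambda$ be the vertical cosphere bundle of $E$. By Lemma \ref{LemGlobal}, both algebra maps
\[
C^*(E)\to\End(\mathcal K)\leftarrow C^*(E')
\]
are quasi-isomorphisms. Composed with $\End(\mathcal K)\to C^*(\Lambda)$, they give the two pull-back maps. We thus get an algebra map of homotopy fiber products
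\[
C^*(E)\times_{\End(\mathcal K)}C^*(E')\longrightarrow C^*(E)\times_{C^*(\Lambda)}C^*(E')=C^*(Z).
\]
Its image $I\subset H^*(Z)$ is an $H^*(B)$-subalgebra which restricts isomorphically onto $H^*(E)$ and $H^*(E')$. In particular,
\begin{equation}\label{eq:split}
H^*(Z)=I\oplus H^*(Z,E'),\qquad H^*(Z,E')=H^{*-n}(E).
\end{equation}
We claim that $\ell(\Theta)\in I$.

Let $A$ be a closed connected stably framed manifold, with $n+\dim A$ divisible by $4$, and let $A\to E$ be a map. Put $N=A\times_BE'$ and let $F$ be the pull-back of $\mathcal K$ to $N$. It is simple along a Legendrian $\Lambda_A$, which is the boundary of the pull-back $P$ of the vertical codisc bundle of $E$. Since $\pi_1(\Lambda_A)=\pi_1(A)$, we can tensor $F$ with a rank one local system on $A$ so that its microsheaf is defined over $\Z$. This does not change its endomorphisms.

We have $\End(F)=C^*(A)$, compatibly with the maps to $C^*(\Lambda_A)$. So $R\Gamma(D'F\otimes F)$ is identified with $C^*(P,\Lambda_A)$, together with its product. The traces agree, as both are determined by the orientation of $\Lambda_A$. Hence $\sign F=\sign P$.

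The projections give a map $N\cup_{\Lambda_A}P\to Z$, and $\theta_P$ is stably the pull-back of $\Theta$. Indeed, the cone over $\Lambda_A$ submerses onto $A$. Rescaling the directions of $T^*A$ deforms its tangent spaces, through Lagrangian subspaces, to the sum of $TA$ and the image under $d\phi$ of the tangent space to the cotangent fiber. The gluing map of $\theta_P$ is thus homotopic to $\mathrm{id}_{TA\otimes\C}\oplus d\phi$.

Let $z_A\in H_*(Z)$ be the image of $c(F)-[P]$. Proposition \ref{PropSign} now gives
\[
\langle\ell(\Theta),z_A\rangle=0 .
\]
The class $z_A$ also vanishes on $I$. By the definition of $c(F)$, evaluation on $z_A$ factors through $C^*(A)\times_{C^*(\Lambda_A)}\End(F)$. A class of $I$ reaches this algebra through $C^*(A)\times_{\End(F)}\End(F)=C^*(A)$, which has no cohomology in degree $n+\dim A$.

On the second summand of \eqref{eq:split}, $z_A$ is evaluation on $\pm[A]\in H_*(E)$. By Serre's theorem, the classes of stably framed manifolds span $H_*(E)$. So a class of degree divisible by $4$ which vanishes on all the $z_A$ lies in $I$. This proves the claim.

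The component of degree $4j$ of $\ell$ is a non-zero multiple of $p_j$ plus decomposable terms. So $I$ contains all Pontryagin classes of $\Theta$. By \eqref{eq:split} it also contains $c_1(\Theta)$, and hence $\Td(\Theta)$. Finally, $I$ is an $H^*(B)$-module and vanishes in degree $\dim Z>\dim E$. By Poincaré duality on $B$, the fiber integral vanishes on $I$. This proves the conclusions of Theorem \ref{ThmMain} in the situations (i)--(iii).

\paragraph{Step 6.}
It remains to treat trivial bundles with $X$ exceptional. The Todd integral is natural in $B$ and, by its Chern--Weil expression, additive under composition. Write $\phi_b=\phi_{b_0}\circ\psi_b$, where $\psi$ takes values in the identity component of the contactomorphism group of $S^*X$. On this group the Todd integral defines a primitive cohomology class of even degree. By situation (iii), this class vanishes on all spheres. As the rational homology of a connected topological group is generated by spherical classes, it is zero.

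We are left with the case where $B$ is a point and, by situation (ii), $\pi_1(X)$ is infinite. After a finite cover, $\pi_1(X)=\Z$ and $X,Y$ are oriented. The map $H^2(Z)\to H^2(X)$ is injective and $\Theta|_X=TX\otimes\C$, so $c_1(\Theta)=0$. The Todd integral is therefore $\hat A(Z)$, which vanishes for odd $n$.

Let $n$ be even. The cohomology of the universal cover of $X$ is generated by one element and satisfies Poincaré duality in the odd dimension $n-1$. So it is that of $S^{n-1}$, and $H^i(X)=H^i(Y)=0$ for $2\leq i\leq n-2$. The Pontryagin classes of $Z$ can then be non-zero only in degrees $n$ and $2n$. The one in degree $n$ restricts to multiples of the signatures of $X$ and $Y$, which vanish. Being zero on both halves of $Z$, it has square zero. Hence $\hat A(Z)$ is a multiple of $\sign Z$. The latter is zero by Novikov additivity, because $\chi(X)=\chi(Y)=0$. This completes the proof of Theorem \ref{ThmMain}.

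\end{document}
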